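# Exact One-Arm Asymptotics and Scaling Limits for the Uniform Spanning Forest in Dimensions Four and Higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the uniform spanning forest of $\mathbb Z^d$, $d\ge4$, and find the exact asymptotics of the probability that the past of the origin has large intrinsic or Euclidean radius. In the critical dimension $d=4$ these probabilities are asymptotic to constant multiples of $(\log m)^{1/3}/m$ and $(\log r)^{2/3}/r^2$. The first was known up to constants and the second up to a factor $(\log r)^{o(1)}$. We also show that the past converges to the Brownian snake in the spatial Gromov–Hausdorff–Prokhorov topology, and that the random walk on the forest converges to Brownian motion on a continuum random tree. The proofs adapt the moment method of Hermon, Li, Yao and Zhang for coalescing random walks, and combine it with a new lower tail bound for the volume that loses no logarithmic factor.

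## 1. Introduction

The *uniform spanning forest* $\mathfrak F$ of $\mathbb Z^d$ is the weak limit of the uniform spanning trees of growing boxes. It is a single tree if and only if $d\le4$ [21]. We assume $d\geq4$ throughout. Every component has one end [5], so each vertex $x$ starts a unique infinite simple path in $\mathfrak F$, called its *future*. The *past* $\mathfrak P(x)$ is the finite tree of vertices whose future contains $x$. By Wilson's algorithm, the futures form a system of coalescing loop-erased random walks.

We write $\gamma$ and $\mathfrak P$ for the future and past of the origin, and $\mathsf d$ for the graph distance in $\mathfrak F$. The quantities of interest are the radii
$$\mathrm{rad}_{\rm int}:=\max_{x\in\mathfrak P}\mathsf d(0,x),\qquad \mathrm{rad}_{\rm ext}:=\max_{x\in\mathfrak P}|x|.$$
For $d\ge5$, Hutchcroft [13] showed that their tails have order $m^{-1}$ and $r^{-2}$. For $d=4$, Hutchcroft and Sousi [14] proved that
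$$\mathbb P(\mathrm{rad}_{\rm int}\ge m)\asymp\frac{(\log m)^{1/3}}{m},\qquad \mathbb P(\mathrm{rad}_{\rm ext}\ge r)=\frac{(\log r)^{2/3+o(1)}}{r^2}.\tag{1.1}$$
Halberstam and Hutchcroft [9] then showed that in $N$ steps the random walk on the four-dimensional tree travels intrinsic distance $N^{1/3}(\log N)^{1/9-o(1)}$ and Euclidean distance $N^{1/6}(\log N)^{2/9+o(1)}$. Both papers expect their $o(1)$ terms to be unnecessary; see in particular [14, Remark 1.3]. This leaves two questions.

(i) Can the $o(1)$ in (1.1) be removed? Do the two probabilities have exact asymptotics, for $d=4$ or for $d\ge5$?

(ii) Does the random walk on the forest have a scaling limit, in particular at the critical dimension?

We answer both questions affirmatively for all $d\ge4$.

### 1.1. Statements of the results

Put $\lambda_n:=1\vee\log n$ if $d=4$, and $\lambda_n:=1$ if $d\ge5$. Define
$$\ell_n:=\beta n\lambda_n^{-1/3},\qquad \kappa_n:=\chi n\lambda_n^{-1},\qquad v_n:=n\kappa_n,\qquad q_n:=\ell_n/v_n .$$
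The constants $\beta,\chi\in(0,\infty)$ depend on $d$. They are chosen so that the loop-erasure of an $n$-step walk has length about $\ell_n$ and capacity about $\kappa_n$ (see Section 2.3).

#### 1.1.1. One-arm probabilities

Let $\mathfrak u$ be the value at $0$ of the positive solution of $\Delta u=d\,u^2$ in the unit ball of $\mathbb R^d$ with infinite boundary values.

**Theorem 1.1.** *For every $d\ge4$, as $m,r\to\infty$,*
$$\mathbb P(\mathrm{rad}_{\rm int}\ge m)\sim\frac{2\beta^2}{\chi}\,\frac{\lambda_m^{1/3}}{m},\qquad \mathbb P(\mathrm{rad}_{\rm ext}\ge r)\sim\frac{\mathfrak u\beta}{\chi}\,\frac{\lambda_{r^2}^{2/3}}{r^2}.$$

#### 1.1.2. The scaling limit of the past

A *spatial tree* $\mathbf T=(T,\mathsf d,o,\mu,\varphi)$ is a compact rooted real tree with a finite measure $\mu$ and a continuous map $\varphi:T\to\mathbb R^d$. We set
$$H:=\max_x\mathsf d(o,x),\qquad W:=\max_x|\varphi(x)|,\qquad V:=\mu(T).$$
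To compare two spatial trees, embed them isometrically in a metric space $Z$. Take the largest of three distances: between the roots, between the graphs of the two maps in $Z\times\mathbb R^d$ (Hausdorff), and between the measures lifted to these graphs (Prokhorov). The infimum over embeddings is the spatial Gromov–Hausdorff–Prokhorov distance $\mathrm d_{\rm GHP}$.

We regard $\mathfrak P$ as a spatial tree, with edges of length $1/\ell_n$, mass $1/v_n$ at each vertex, and $\varphi(x)=x/\sqrt n$ extended linearly along edges. Let $\mathbb N_n$ be its law divided by $q_n$.

Let $e$ be a Brownian excursion under Itô's measure, normalized so that $\{\sup e>x\}$ has measure $1/x$. Consider the measured real tree coded by $2e$, and let $\varphi$ be Brownian motion indexed by it, with covariance $I/d$ per unit length. We denote the resulting $\sigma$-finite measure by $\mathbb N$. It is the excursion measure of the Brownian snake, and by [18, Chapters III–V],
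$$\mathbb N(H>t)=2/t,\qquad \mathbb N(W>r)=\mathfrak u/r^2,\qquad \mathbb N(V>v)=\sqrt{2/(\pi v)}.\tag{1.2}$$

**Theorem 1.2.** *For $\Phi\in\{H,W,V\}$ and $a>0$, the restriction of $\mathbb N_n$ to $\{\Phi>a\}$ converges weakly, with respect to $\mathrm d_{\rm GHP}$, to the restriction of $\mathbb N$.*

#### 1.1.3. The whole component and its random walk

Let $\mathbf U_n$ be the component of the origin, rooted at $0$ and rescaled as above. Let $\mathbf U$ be the self-similar continuum random tree of Aldous [1] with its Brownian embedding. It is a half-line, embedded by a Brownian motion with covariance $I/d$, onto which spatial trees are grafted as a Poisson process of intensity $\mathrm dt\otimes\mathbb N$. The *local distance* between two trees is $\int_0^\infty e^{-r}(1\wedge\delta_r)\,\mathrm dr$, where $\delta_r$ is the $\mathrm d_{\rm GHP}$ distance between their balls of radius $r$ about the roots.

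Let $(Z_i)$ be simple random walk on $\mathfrak F$ from $0$. Let $(\mathcal Z_t)$ be Brownian motion on $\mathbf U$ from $o$, that is, the diffusion with resistance metric $\mathsf d$ and speed measure $\mu$.

**Theorem 1.3.** *The trees $\mathbf U_n$ converge in law to $\mathbf U$ in the local distance. Under the annealed law, locally uniformly in $t$,*
$$\Big(\ell_n^{-1}\mathsf d\big(0,Z_{\lfloor2\ell_nv_nt\rfloor}\big),\ n^{-1/2}Z_{\lfloor2\ell_nv_nt\rfloor}\Big)_{t\ge0}\Longrightarrow\big(\mathsf d(o,\mathcal Z_t),\varphi(\mathcal Z_t)\big)_{t\ge0}.$$

For $d=4$, the displacements after $N$ steps therefore converge in law when divided by exactly $N^{1/3}(\log N)^{1/9}$ and $N^{1/6}(\log N)^{2/9}$.

### 1.2. Discussion and related previous works

#### 1.2.1. Scaling limits of spanning trees

Van der Hofstad [11, Section 6.2] proposed a super-Brownian limit for $d>4$. On tori, Gromov-weak convergence to the continuum random tree is due to Peres and Revelle [22] for $d\ge5$ and to Schweinsberg [23] for $d=4$. The use of capacity as a branching rate comes from these works. Archer, Nachmias and Shalev [2] obtained Gromov–Hausdorff–Prokhorov convergence on tori for $d\geq5$ by proving a lower mass bound, following [4].

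The closest result is the recent theorem of Liu [19]. For $d=4$, it gives convergence of $\mathbf U_n$ in the local spatial Gromov-weak topology, together with the limit law and first moment of ball volumes. Our Proposition 4.1 is a version for moment measures of this kind of convergence, and in $d=4$ it should be seen as a variant of Liu's theorem. Gromov-weak convergence sees only points sampled from the volume measure. It does not exclude long branches of small volume, which could dominate the one-arm events. Excluding them is the main new step here.

#### 1.2.2. From moments to survival probabilities

Passing from moments to a sharp survival probability goes back to Bramson and Griffeath [6], and was developed for high-dimensional models by van der Hofstad and Holmes [12]. Cabezas, Croydon, Fribergh and Kawamoto [7] recently combined moment convergence with a lower mass bound to find the one-arm constant in high-dimensional percolation.

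The arguments of [6, 12] restart the process from a thin generation. For the four-dimensional tree, the available substitute is a stochastic domination that costs a factor $(\log n)^{1/3}$, as explained in [14]. We use neither this domination nor the one-arm estimates of [13, 14].

### 1.3. Ingredients of the proofs

Our scheme is taken from Hermon, Li, Yao and Zhang [10]. They write the density of coalescing random walks as $\mathbb E[1/N]$, where $N$ is the size of the cluster of a tagged particle. They compute the moments of $N$ by reversing time, which turns coalescing paths into a branching structure weighted by non-collision probabilities. A separate rough bound, proved with Poisson particles, controls $N$ near zero.

We apply the same reversal to the branches of Wilson's algorithm. Each new branch becomes a walk that leaves the existing tree and must avoid it. The non-collision probabilities add up to a capacity, and this gives the moments of the Brownian snake.

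To control small volumes, we prove that the past of $\gamma_m$ has a superpolynomial lower tail, uniformly in $m$. We launch a sparse Poisson family of walks near many separated pieces of $\gamma$ and show that one of them attaches. The large deviation estimates this requires fail for the underlying walk in $d=4$, because of long loops. We recover them by conditioning on the loop-erasure, which makes the loops independent. This device comes from the typical time method of [14].

Finally, we cut the forest into paths along which the volume of the past at most doubles, much as in the heavy path decomposition [24]. The identity behind $\mathbb E[1/N]$ then shows that long paths of small volume are rare.

### 1.4. Further problems

**Problem 1.4.** Determine the logarithmic corrections for sandpile avalanches in $\mathbb Z^4$, as asked in [14].

**Problem 1.5.** Find the order of the error terms in Theorem 1.1 for $d=4$.

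### Organization of the paper

Section 2 collects facts about random walks, with routine proofs deferred to Appendix A. Section 3 contains the volume bounds, and Section 4 the moment computation. Section 5 proves the three theorems.

## 2. Preliminaries: random walks and loop-erasure

The parameter $n$ is large and real, and times and indices are rounded down. Constants may depend on $d$ and on parameters declared fixed. We write $O(n^{-\infty})$ for a quantity that is $O(n^{-p})$ for all $p$. We write $B(x,r)$ for a Euclidean ball, $|\eta|$ for the number of steps of a path $\eta$, and
$$s_n:=n(\log n)^{-1/4}.$$

### 2.1. Capacity

Let $X$ be simple random walk, with transition probabilities $p_t$ and Green function $G$. We use the standard bounds [16]
$$p_t(x,y)\le Ct^{-d/2},\qquad G(x,y)\asymp(1+|x-y|)^{2-d},\qquad \mathbb P_0\big(\max_{s\le t}|X_s|\ge y\big)\le Ce^{-cy^2/t}.$$
For a finite set $A$ and $u\in A$, let $e_A(u):=\mathbb P_u(X[1,\infty)\cap A=\emptyset)$ and $\mathrm{Cap}(A):=\sum_u e_A(u)$. Capacity is monotone and submodular. The last exit decomposition gives
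$$\mathbb P_x(X\text{ hits }A)=\sum_uG(x,u)e_A(u),\qquad \mathbb P_x(X[s,\infty)\text{ hits }A)\le C\,\mathrm{Cap}(A)\,s^{1-d/2}.\tag{2.1}$$

Let $\mathcal E(A,B):=\sum_{u,y}e_A(u)G(u,y)e_B(y)$. By (2.1) it is monotone and subadditive in $B$, and at most $\mathrm{Cap}(B)$. Since $e_A+e_B-e_{A\cup B}$ has nonnegative energy,
$$\mathrm{Cap}(A\cup B)\ge\mathrm{Cap}(A)+\mathrm{Cap}(B)-2\mathcal E(A,B).\tag{2.2}$$

We also need the finite-time capacity $\mathrm{Cap}_T(A):=\sum_{u\in A}\mathbb P_u(X[1,T]\cap A=\emptyset)$.

**Lemma 2.1.** *Uniformly over $N\ge s_n$ and sets with $\mathrm{Cap}(A)=O(\kappa_n)$,*
$$\sum_{T=0}^N\mathrm{Cap}_T(A)\le(1+o(1))N\,\mathrm{Cap}(A),\qquad \mathrm{Cap}_{s_n}(A)=\mathrm{Cap}(A)+o(\kappa_n).$$

### 2.2. Loop-erasure and Wilson's algorithm

Let $\eta=\mathrm{LE}(\omega)$ be the loop-erasure of a path $\omega$. Let $\sigma_i$ be the last time that $\omega$ visits $\eta_i$, with $\sigma_{-1}=-1$. We call $\omega[\sigma_{i-1}+1,\sigma_i]$ the $i$-th *loop*. For $i<j$,
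$$\eta[i+1,j]=\mathrm{LE}(\omega[\sigma_i+1,\sigma_j]).\tag{2.3}$$

Give a finite path $\omega$ the weight $(2d)^{-|\omega|}$. Let $w_A(\eta)$ be the total weight of the paths that avoid $A$ and have loop-erasure $\eta$, and put $w:=w_\emptyset$. The $i$-th loop is an arbitrary loop at $\eta_i$ avoiding $A\cup\eta[0,i-1]$. Hence $w_A(\eta)$ is $(2d)^{-|\eta|}$ times a product of killed Green functions. This product does not depend on the order of the vertices [16, Chapter 9], so $w_A$ is invariant under reversal of $\eta$.

By Wilson's algorithm [5], we may take $\gamma=\mathrm{LE}(X)$ with $X_0=0$. Given the union $A$ of finitely many futures, the future of another vertex follows the loop-erasure of an independent walk stopped on hitting $A$. Decomposing $X$ at time $\sigma_m$ gives
$$\mathbb P\big(\gamma[0,m]=\eta,\ \gamma[m,\infty)\in\cdot\,\big)=w(\eta)\,\mathbb P_{\eta_m}\big(X[1,\infty)\cap\eta=\emptyset,\ \mathrm{LE}(X)\in\cdot\,\big).\tag{2.4}$$
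Moreover, given $\gamma[0,m]=\eta$, the law of $X[0,\sigma_m]$ is proportional to the weight on paths with loop-erasure $\eta$.

### 2.3. Known laws of large numbers

A time $t$ is a *cut time* if $X[0,t]\cap X(t,\infty)=\emptyset$. Let $\rho_t:=\#\{i\geq0:\sigma_i\le t\}$. We use the following results.

**(F1)** For fixed $0\le a<b$, there is a cut time in $[an,bn]$ with probability tending to one. For $d=4$, an interval $[s,t]$ with $t-s\ge t(\log t)^{-6}$ has no cut time with probability at most $C\log\log t/\log t$ [15, Section 7.7 and Lemma 7.7.4].

**(F2)** $\mathbb E\,\mathrm{Cap}(X[0,n])\le Cn/\lambda_n$. This is trivial for $d\geq5$; see [3] for $d=4$.

**(F3)** There is $\beta\in(0,\infty)$ such that $\mathbb E\rho_n\sim\ell_n$ and $\rho_n/\ell_n\to1$ in probability. See [15, Section 7.7]. For $d=4$, the existence of $\beta$ follows from [17], as recalled in Appendix A.

**(F4)** $\lambda_m^{2/3}\,\mathrm{Cap}(\gamma[0,m])/m$ converges almost surely to a finite constant, by Markering [20, Theorems 1.4 and 1.8]. The constant is positive by the capacity lower bounds of [14]. We denote it by $\chi/\beta$, so that $\mathrm{Cap}(\gamma[0,t\ell_n])/\kappa_n\to t$.

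For a finite path $\omega$, let $\Lambda(\omega)$ be the largest number of vertices in the loop-erasure of a subpath of $\omega$.

**Lemma 2.2.** *For a suitable constant $C$,*
$$\mathbb P\big(\Lambda(X[0,n])>C\ell_n\big)+\mathbb P\big(\mathrm{Cap}(X[0,n])>C\kappa_n\big)\le Ce^{-n^{1/3}}.$$

Call a path $\omega$ *small* if $\Lambda(\omega)/\ell_n$, $\mathrm{Cap}(\omega)/\kappa_n$ and $\mathrm{diam}(\omega)/\sqrt n$ are all at most $(\log n)^{-1/16}$. By Lemma 2.2 and the Gaussian bound,
$$\mathbb P(X[0,s_n]\text{ is not small})\le Ce^{-c(\log n)^{1/8}}=o(\kappa_n/\ell_n).\tag{2.5}$$

The *rescaling* of a finite path $\xi$ is the pair $(t,f)$, where $t=|\xi|/\ell_n$ and $f(s)=(\xi_{(s\wedge t)\ell_n}-\xi_0)/\sqrt n$, interpolated linearly. Let $\mathbf B_t$ be the law of Brownian motion with covariance $I/d$ stopped at time $t$. A sequence of random paths $\xi$ is *regular* if
$$\max_{i\le j}\big|\mathrm{Cap}(\xi[i,j])/\kappa_n-(j-i)/\ell_n\big|\to0\quad\text{in probability.}$$

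**Lemma 2.3.** *Fix $t>0$.*

*(a) The path $\gamma[0,t\ell_n]$ is regular, and its rescaling converges in law to $\delta_t\otimes\mathbf B_t$.*

*(b) Let $X$ follow a deterministic small path for $s_n$ steps and then continue as a simple random walk. If $T/n\to t$, the conclusions of (a) hold for $\xi=\mathrm{LE}(X[0,T])$. Moreover $\mathcal E(A_n,\xi)/\kappa_n\to0$ in probability for any deterministic sets with $\mathrm{Cap}(A_n)=O(\kappa_n)$.*

## 3. General bounds on the volume of the past

This section proves the following estimate and its corollary. They play the role of the rough density bound in [10].

**Theorem 3.1.** *For every $p\geq1$ there is $C_p$ such that for all $m\ge1$ and $\varepsilon>0$,*
$$\mathbb P\big(|\mathfrak P(\gamma_m)|\le\varepsilon m^2\lambda_m^{-1/3}\big)\le C_p\varepsilon^p.$$

**Corollary 3.2.** *There are constants $C,C_1$ such that the following hold.*

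*(a) $\mathbb P(|\mathfrak P|\ge v_n)\le Cq_n$.*

*(b) Let $R\ge1$ and $\varepsilon\le1$. Outside an event of probability at most $CR\varepsilon q_n$, every $x\in\mathfrak P$ with $\mathsf d(0,x)\le R\ell_n$ and $|\mathfrak P(x)|\le\varepsilon v_n$ satisfies*
$$\mathsf d(x,y)\le C_1\varepsilon^{1/8}\ell_n\quad\text{and}\quad|x-y|\le C_1\varepsilon^{1/8}\sqrt n\qquad\text{for all }y\in\mathfrak P(x).$$

Taking $x=0$ and $\varepsilon=1$ gives $\mathbb P(\mathrm{rad}_{\rm int}>C_1\ell_n)\le Cq_n$. Since $q_{Kn}\sim q_n/K$, it follows that
$$\lim_{R\to\infty}\limsup_{n\to\infty}\mathbb N_n(H>R\text{ or }V>R)=0.\tag{3.1}$$

### 3.1. Removing long loops

Call a finite path *tame* if its loops of duration at least $b_n:=n(\log n)^{-33}$ have total duration less than $s_n$.

**Lemma 3.3.** *Fix $R$. Uniformly in $A$ and in $\eta$ with $|\eta|\le R\ell_n$, tame paths carry a fraction $1-o(1)$ of the weight $w_A(\eta)$.*

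*Proof.* Under the normalized weight, each loop has duration $t$ with probability at most $p_t(0,0)$, since the normalizing Green function is at least $1$. By Markov's inequality, the fraction that is not tame is at most
$$\frac{C\ell_n}{s_n}\sum_{t\ge b_n}t^{-d/2}(t\wedge s_n).$$
This is $O((\log n)^{-1/12}\log\log n)$ for $d=4$, and $O((\log n)^{1/4}b_n^{-1/2})$ for $d\ge5$. ∎

In particular, for $m\le\ell_n$ and any event $E$ determined by $\gamma[0,m]$,
$$\mathbb P(E)\le2\,\mathbb P(E,\ X[0,\sigma_m]\text{ is tame}).\tag{3.2}$$

Split time into *blocks* $[(j-1)L,jL]$. Call the block $[0,L]$ *good* if the following two conditions hold.

- We have $\mathrm{diam}\,X[0,L]\le K_0\sqrt L$.
- The finite path $X[0,L]$ has cut times $a\in[L/4,3L/8]$ and $b\in[5L/8,3L/4]$ such that $\mathrm{LE}(X[a+1,b])$ has at least $\ell_L/5$ vertices and capacity at least $\kappa_L/5$.

We call this loop-erasure the *core* of the block. Other blocks are treated by translation, so blocks are good independently.

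By (F1) and (F3), with probability tending to one there are such times $a,b$ for which $\mathrm{LE}(X[a+1,b])$ contains $\gamma[0.38\ell_L,0.62\ell_L]$. By Lemma 2.3(a), we can therefore fix $K_0$ so that a block is good with probability at least $0.9$ for all large $L$.

**Lemma 3.4.** *Let $L=\lfloor n/J\rfloor$ with $1\le J\le(\log n)^{32}$, and suppose that $X[0,T]$ is tame. With at most $9s_n/L=o(J)$ exceptions, the cores of the good blocks contained in $[0,T]$ are disjoint subpaths of $\mathrm{LE}(X[0,T])$.*

*Proof.* A loop of duration $D\ge L/4\ge b_n$ meets at most $D/L+2\le9D/L$ blocks. So at most $9s_n/L$ blocks meet such a loop.

In any other good block, the loop interval $[\sigma_{i-1}+1,\sigma_i]$ containing $a$ lies inside the block. The walk is at the same vertex at both ends of this interval, and $a$ is a cut time of the block. Hence $a=\sigma_i$. Likewise $b=\sigma_j$ for some $j$, and (2.3) applies. ∎

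**Lemma 3.5.** *Fix $R\ge1$. There is $K$ such that the following hold for large $n$, where the sums are over paths from the origin with $|\eta|\le R\ell_n$.*

*(a) For $T\ge13Rn$, the probability that some $X[0,T']$ with $T'\ge T$ is tame and has loop-erasure of length at most $R\ell_n$ is at most $\exp(-c(\log n)^2T/n)$.*

*(b) $\sum_\eta w(\eta)\le Kn$ and $\sum_\eta w(\eta)\mathbf 1[\mathrm{Cap}(\eta)>K\kappa_n]=O(n^{-\infty})$.*

*(c) $\mathbb P(\max_{i\le\ell_n}|\gamma_i|\ge y\sqrt n)\le Ce^{-cy}$ for all $y>0$.*

*Proof.* Take $J=(\log n)^2$. On the event in (a), Lemma 3.4 shows that $[0,T]$ contains at most $5(R\ell_n+1)/\ell_L+o(J)\le6RJ$ good blocks. This is at most half of its blocks, so Hoeffding's inequality gives (a).

By Lemma 3.3,
$$w(\eta)\le2\sum_T\mathbb P(X[0,T]\text{ is tame},\ \mathrm{LE}(X[0,T])=\eta).$$
After summing over $\eta$, the terms with $T\ge13Rn$ contribute $O(n^{-\infty})$ by (a). The remaining terms give (b), using Lemma 2.2 for the second sum.

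For (c) we may assume $y\ge13$. By (3.2) and (a) with $R=1$, the probability is at most $2e^{-cy}+2\mathbb P(\max_{t\le yn}|X_t|\ge y\sqrt n)$. ∎

### 3.2. Separated pieces of the future

Let $k$ be an integer with $k_0\le k\le(\log n)^2$, where $k_0$ is a large constant. Set
$$I:=k^4,\qquad J:=k^{16},\qquad L:=\lfloor n/J\rfloor .$$
Let $\mathcal G$ be the event that $\gamma[0,\ell_n/2]$ has subpaths $\eta^1,\dots,\eta^I$ such that, for some points $z_1,\dots,z_I$,
$$\eta^i\subset B(z_i,K_0\sqrt L),\qquad\mathrm{Cap}(\eta^i)\ge\kappa_L/5,\qquad|z_i-z_j|>I\sqrt L\quad(i\ne j).$$

**Lemma 3.6.** $\mathbb P(\mathcal G^c)\le Ce^{-k}$.

*Proof.* Let $m=\lfloor\ell_n/2\rfloor$. By (3.2) we may assume that $X[0,\sigma_m]$ is tame. By Lemma 2.2, for a small constant $c_0$ we have $\sigma_m\ge c_0n$ except with probability $Ce^{-cn^{1/3}}$. Except with probability $e^{-cJ}$, at least $0.8N$ of the first $N:=\lfloor c_0J\rfloor$ blocks are good. By Lemma 3.4, at least $N/2$ of their cores then lie in $\gamma[0,m]$.

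From any starting point, the chain $(X_{jL})_{j\geq0}$ visits a ball of radius $I\sqrt L$ at most $1+\sum_{j\ge1}(1\wedge CI^dj^{-d/2})\le CI^2$ times in expectation. By the Markov property, the number of visits exceeds $y$ with probability at most $Ce^{-cy/I^2}$. So, except with probability $CJe^{-cJ/I^3}=CJe^{-ck^4}$, each $j<N$ has at most $N/(2I)$ indices $j'\ge j$ with $|X_{j'L}-X_{jL}|\le I\sqrt L$.

Among the $N/2$ blocks found above, repeatedly choose the earliest remaining one and discard all those starting within distance $I\sqrt L$ of its starting point. This yields at least $I$ blocks. Their cores and starting points witness $\mathcal G$. ∎

### 3.3. Proof of Theorem 3.1

We keep the notation of Section 3.2 and show that for large $n$,
$$\mathbb P\big(|\mathfrak P(\gamma_{\ell_n})|\le v_L\big)\le Ce^{-k}.\tag{3.3}$$
Since $v_L\ge k^{-32}v_n/2$, this gives
$$\mathbb P\big(|\mathfrak P(\gamma_{\ell_n})|\le\varepsilon v_n\big)\le C\exp\big(-c\min\{\varepsilon^{-1/32},(\log n)^2\}\big).$$
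The left side vanishes unless $\varepsilon\ge1/v_n$, so it is at most $C_p\varepsilon^p$. As $v_n\asymp\ell_n^2\lambda_n^{-1/3}$, the theorem follows for large $m$. It is trivial for bounded $m$.

By Lemma 3.5(b), we can fix an integer $m\in[\ell_n/2,\ell_n]$ with
$$\sum_{|\eta|=m}w(\eta)\le Cn/\ell_n\le C\lambda_n.\tag{3.4}$$
It suffices to prove (3.3) for the smaller set $\mathfrak P(\gamma_m)$.

On $\mathcal G$, choose the $\eta^i$ and $z_i$ as functions of $\gamma[0,\ell_n/2]$. Put $U_i:=B(z_i,K_0\sqrt L)$. Given $\gamma$, sample a Poisson process of infinite walks with intensity
$$\nu:=\frac{1}{k^2v_L}\sum_{i=1}^I\sum_{x\in U_i}\mathbb P_x .$$
Continue Wilson's algorithm with these walks, in an independent random order, and then complete the forest. Given $\gamma$, the forest is independent of the starting points. Hence
$$\mathbb P(\mathcal G,\ \text{no starting point lies in }\mathfrak P(\gamma_m))\ge e^{-1}\,\mathbb P(\mathcal G,\ |\mathfrak P(\gamma_m)|\le v_L).\tag{3.5}$$
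We bound the left side in three steps.

*Step 1: many walks reach $\gamma[0,m]$.* Call a walk from $U_i$ a *candidate* if it hits $\eta^i$, and its range up to that time lies in $B(z_i,K_1\sqrt L)$ and has capacity at most $K_2\kappa_L$. We call this range its *trace*.

By (2.1), a walk from $x\in U_i$ hits $\eta^i$ with probability at least $c\,\mathrm{Cap}(\eta^i)L^{1-d/2}$. For a large constant $K_1$, the probability that it does so after time $K_1L$, or after leaving $B(z_i,K_1\sqrt L)$, is at most half of this bound. For a large constant $K_2$, Lemma 2.2 makes the event $\mathrm{Cap}(X[0,K_1L])>K_2\kappa_L$ negligible.

Since $v_L=L\kappa_L$, the candidates from $U_i$ have $\nu$-measure at least $ck^{-2}$. The $I=k^4$ balls contribute independently. Thus at least $2k$ of them produce a candidate, except with probability $e^{-ck^2}$.

Give the walks independent uniform marks. In each of the first $2k$ such balls, *select* the candidate with the smallest mark. Given the selected walks and their marks, the other walks form a Poisson process of intensity at most $\nu$. The $2k$ selected traces are disjoint.

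*Step 2: few traces are intercepted.* Let $F$ be a selected trace. By (2.1),
$$\nu(\text{hit }F)\le\frac{C\kappa_L}{k^2v_L}\Big(L+I\cdot L^{d/2}(I\sqrt L)^{2-d}\Big)\le Ck^{-2}.$$
From a point of one selected trace, a walk hits a given other one with probability at most
$$C\kappa_L(I\sqrt L)^{2-d}\le Ck^{-8}\lambda_n^{-1}=:\varrho .$$

Suppose that the unselected walks meet at least $k$ selected traces. Assign to each of $k$ such traces one walk that meets it. List the traces assigned to each walk in the order in which it hits them. There are at most $(2k)^k2^k$ such families of lists. The walks that realize a given list of length $j$ have $\nu$-measure at most $Ck^{-2}\varrho^{j-1}\le(Ck^{-2})^j$. By the Mecke formula, this event has probability at most $(C/k)^k$.

Similarly, a simple random walk from any point meets at least $k$ selected traces with probability at most $(2k)^k\varrho^{k-1}$. The traces depend on $\gamma$ only through $\gamma[0,m]$. By (2.4) and (3.4), the probability that $\gamma[m,\infty)$ meets at least $k$ of them is at most
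$$C\lambda_n(2k)^k\varrho^{k-1}\le Ce^{-k}.$$

*Step 3: one walk attaches.* Outside the events above, some selected trace meets neither $\gamma[m,\infty)$ nor an unselected walk. In Wilson's algorithm, each other selected walk contributes only a subset of its own trace. Therefore this candidate first meets the current forest in $\gamma[0,m]$, and its starting point lies in $\mathfrak P(\gamma_m)$.

The left side of (3.5) is thus at most $Ce^{-k}$. With Lemma 3.6, this proves (3.3). ∎

### 3.4. Proof of Corollary 3.2

Say that $x$ has *level* $j$ if $2^j\le|\mathfrak P(x)|<2^{j+1}$. Such a vertex has at most one child of level $j$. So the vertices of level $j$ form disjoint finite paths, which we call *$j$-chains*. The *bottom* of a chain is its vertex with the smallest past.

Let $M_j$ be the first $m$ with $|\mathfrak P(\gamma_m)|\ge2^{j+1}$, and let $N_j:=\max_{i\le M_j}|\gamma_i|$. Put
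$$m_j:=2^{j/2}\lambda_{2^j}^{1/6},\qquad r_j:=2^{j/4}\lambda_{2^j}^{1/4}.$$
Theorem 3.1 with $m=ym_j$ gives $\mathbb P(M_j>ym_j)\le C_py^{-p}$. Lemma 3.5(c), applied to the first $ym_j$ steps of $\gamma$, then gives $\mathbb P(N_j>yr_j)\le C_py^{-p}$. Hence
$$M_j/m_j\text{ and }N_j/r_j\text{ have moments of all orders, bounded uniformly in }j.\tag{3.6}$$

For an increasing function $f\ge0$, let the bottom $b$ of each $j$-chain $\mathfrak c$ send mass $f(\#\mathfrak c,\mathrm{diam}\,\mathfrak c)/|\mathfrak P(b)|$ to every vertex of $\mathfrak P(b)$. The origin receives mass from at most one chain, and that chain lies in $\gamma[0,M_j)$. By translation invariance, the expected mass sent equals the expected mass received. Thus
$$\mathbb E\big[f(\#\mathfrak c,\mathrm{diam}\,\mathfrak c);\ 0\text{ is the bottom of a $j$-chain }\mathfrak c\big]\le2^{-j}\,\mathbb Ef(M_j,2N_j).\tag{3.7}$$
With $f(a,b)=a$, the left side equals the probability that $0$ has level $j$, again by translation invariance. This probability is therefore at most $C2^{-j}m_j$. Summing over $j$ with $2^{j+1}>v_n$ proves (a).

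For (b), let $C_1:=\sum_{i\ge0}2^{-i/8}$ and $\varepsilon_j:=2^j/v_n$. For $\varepsilon_j\le1$, call a $j$-chain *bad* if
$$\#\mathfrak c>\varepsilon_j^{1/8}\ell_n\qquad\text{or}\qquad1+\mathrm{diam}\,\mathfrak c>\varepsilon_j^{1/8}\sqrt n .$$
If a chain $\mathfrak c$ has a vertex in $\mathfrak P$ at depth at most $(R+C_1)\ell_n$, then $0$ is among the first $\#\mathfrak c+(R+C_1)\ell_n$ vertices of the future of its bottom. Also $m_j\le C\varepsilon_j^{1/2}\ell_n$ and $r_j\le C\varepsilon_j^{1/4}\sqrt n$. By translation invariance, (3.6) and (3.7), the probability that this happens for some bad $j$-chain is at most
$$C2^{-j}R\ell_n\varepsilon_j^2=CR\varepsilon_jq_n .$$
The sum over all $j$ with $\varepsilon_j\le\varepsilon$ is at most $CR\varepsilon q_n$.

Suppose that none of these events occurs, and let $x,y$ be as in the statement. The path from $x$ to $y$ passes through chains of strictly decreasing levels, all with $\varepsilon_j\le\varepsilon$. By induction along the path, each chain is entered at depth at most $(R+C_1)\ell_n$, and so is not bad. Adding the lengths and diameters of these chains proves (b). ∎

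## 4. Moments, time reversal and branching structures

### 4.1. The moment measures

Given points $x_1,\dots,x_k$ of a rooted tree, let $\xi_1$ be the path from the root to $x_1$. For $j\ge2$, let $\xi_j$ be the path to $x_j$ from the nearest point of $\xi_1\cup\dots\cup\xi_{j-1}$.

In a spatial tree, we record the length $t_j$ of $\xi_j$ and the increment function $f_j$ of $\varphi$ along it. For $j\ge2$, we also record the first branch $i_j$ containing the starting point of $\xi_j$, and the position $a_j\in[0,t_{i_j}]$ of that point. These data form the *code* $\mathbf s_k$. Codes carry the product topology, with the uniform norm on the $f_j$.

Let $\mathcal M_n^k$ and $\mathcal M^k$ be the images of $\mathbb N_n(\mathrm d\mathbf T)\mu^{\otimes k}$ and $\mathbb N(\mathrm d\mathbf T)\mu^{\otimes k}$ under the code. The formula for the marginals of Itô's measure [18, Theorem III.4] says, in our normalization, that each binary tree with $k$ labelled leaves has Lebesgue distributed edge lengths. Equivalently,
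$$\mathcal M^1=\mathrm dt\,\mathbf B_t(\mathrm df),\qquad \mathcal M^{k+1}=\mathcal M^k\otimes\Big(\sum_{i\le k}\delta_i\,\mathbf 1_{[0,t_i]}(a)\,\mathrm da\Big)\mathrm dt\,\mathbf B_t(\mathrm df).\tag{4.1}$$

**Proposition 4.1.** *For all $k,R\geq1$, the restriction of $\mathcal M^k_n$ to $\{t_1,\dots,t_k\le R\}$ converges weakly to the restriction of $\mathcal M^k$.*

### 4.2. Reversing a branch

For the rest of this section, $R$ is fixed and all measures are restricted as in Proposition 4.1. We lift $\mathcal M_n^k$ to a measure on *configurations* $(\xi_1,\dots,\xi_k,\gamma)$. Write $S:=\xi_1\cup\dots\cup\xi_k$ and $A:=S\cup\gamma$.

**Lemma 4.2.** *The measure $\mathcal M^1_n$ is $\ell_n^{-1}$ times the sum over $m\le R\ell_n$ of the laws of the pair consisting of the reversal of $\gamma[0,m]$ and of $\gamma[m,\infty)$, translated by $-\gamma_m$. The measure $\mathcal M_n^{k+1}$ is obtained from $\mathcal M_n^k$ by adding a branch according to the kernel*
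$$\mathcal K_n(\cdot)=\frac1{v_n}\sum_{u\in S}\sum_{T\ge0}\mathbb P_u\big(X[1,T]\cap A=\emptyset,\ |\mathrm{LE}(X[0,T])|\le R\ell_n,\ \mathrm{LE}(X[0,T])\in\cdot\,\big).\tag{4.2}$$

*Proof.* The first claim follows by translating $x_1$ to the origin, since $q_nv_n=\ell_n$.

For the second, let $\eta$ be a simple path outside $A$ from a neighbor of $u\in S$ to a vertex $x$. By Wilson's algorithm and reversal invariance of $w_A$, the future of $x$ follows $\eta$ backwards and then steps to $u$ with conditional probability
$$(2d)^{-1}w_A(\eta)=\sum_{T\geq1}\mathbb P_u\big(X[1,T]\cap A=\emptyset,\ \mathrm{LE}(X[1,T])=\eta\big).$$
Now sum over $u$ and $\eta$. The terms with $T=0$ account for $x\in S$. ∎

### 4.3. Proof of Proposition 4.1

Put $\gamma^Q:=\gamma\cap B(0,Q\sqrt n)$ and $A^Q:=S\cup\gamma^Q$. We prove the proposition by induction on $k$, together with the two statements below. In them, convergence and tightness refer to $\mathcal M_n^k$-measure.

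**(H1)** Each branch $\xi_j$ is regular.

**(H2)** For every fixed $Q$, the ratio $\mathrm{Cap}(\gamma^Q)/\kappa_n$ is tight, and
$$\mathrm{Cap}(A^Q)=\mathrm{Cap}(\gamma^Q)+\sum_{j\le k}\mathrm{Cap}(\xi_j)-o(\kappa_n).$$

*The case $k=1$.* The proposition and (H1) follow from Lemmas 4.2 and 2.3(a), and the reversibility of Brownian increments.

By (F3) and (2.1), the path $\gamma[M\ell_n,\infty)$ stays at distance more than $Q\sqrt n$ from $\gamma[0,R\ell_n]$ with probability tending to one as $n\to\infty$ and then $M\to\infty$. On this event, the set corresponding to $\gamma^Q$ before translation is contained in $\gamma[m,M\ell_n]$. By regularity, the capacities of $\gamma[0,m]$ and $\gamma[m,M\ell_n]$ are additive up to $o(\kappa_n)$. By submodularity, this remains true when the second path is replaced by a subset. This gives (H2).

Now assume the three statements for $k$.

*Step 1: truncation and uniform integrability.* By Lemma 3.3, the paths $X[1,T]$ that are not tame carry a fraction $o(1)$ of the mass of (4.2), uniformly over configurations. By Lemma 3.5(a), the tame paths with $T>14Rn$ carry mass $O(n^{-\infty})$.

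Suppose that every branch has capacity at most $K\kappa_n$, with $K$ from Lemma 3.5. By Lemma 2.1, for fixed $a>0$ the terms with $T\le an$ have mass at most
$$v_n^{-1}\sum_{T\le an}\mathrm{Cap}_T(S)\le Ca.\tag{4.3}$$
On such configurations, the total mass of $\mathcal K_n$ is therefore bounded.

In general, the $\mathcal M_n^{k+1}$-weight of given branches is at most $\prod_jw(\xi_j)$, by (2.4) and Lemma 4.2. There are polynomially many choices of attachment points. By Lemma 3.5(b), configurations with a branch of capacity above $K\kappa_n$ have total weight $O(n^{-\infty})$.

Consequently, a set of $\mathcal M^k_n$-measure $\delta$ contributes at most $C\delta+o(1)$ to $\mathcal M_n^{k+1}$. With an error of the same size, we may restrict (4.2) to $\delta n\le T\le14Rn$.

Fix $\delta>0$, and then a large $Q$. After discarding a set of measure $\delta+o(1)$, the induction hypothesis lets us assume the following:

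- the code lies in a fixed compact set, and $S\subset B(0,Q\sqrt n/2)$;
- $\mathrm{Cap}(A^Q)=O(\kappa_n)$;
- (H1) and (H2) hold with uniform errors.

*Step 2: the position of the branch point.* Let $e:=e_{A^Q}$. Every subset of $A^Q$ has $e$-mass at most its capacity. Given a segment $\zeta$ of a branch, cover $A^Q$ by $\zeta$, the two remaining parts of that branch, the other branches, and $\gamma^Q$. By (H1) and (H2), their capacities sum to $e(A^Q)+o(\kappa_n)$. Hence, uniformly in $\zeta$,
$$e(\zeta)/\kappa_n=|\zeta|/\ell_n+o(1).\tag{4.4}$$

*Step 3: the non-collision event is decided early.* Let $E$ be the event that $X[0,s_n]$ is small and $X[1,s_n]\cap A^Q=\emptyset$. By Lemma 2.1 and (2.5),
$$\sum_{u\in S}|\mathbb P_u(E)-e(u)|=o(\kappa_n).\tag{4.5}$$
For $\delta n\le T\le14Rn$, the events $E$ and $\{X[1,T]\cap A=\emptyset\}$ can differ in only three ways. In each case we sum the probability over $u\in S$.

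1. The path $X[0,s_n]$ is not small. This contributes $o(\kappa_n)$, by (2.5).
2. The first return to $A^Q$ occurs at a finite time after $s_n$. This contributes at most $\mathrm{Cap}_{s_n}(A^Q)-\mathrm{Cap}(A^Q)=o(\kappa_n)$.
3. The event $E$ occurs and the walk leaves $B(0,Q\sqrt n)$ by time $14Rn$. By the Markov property at time $s_n$, (4.4) and (4.5), this contributes at most $Ce^{-cQ^2}\kappa_n$, with $c,C$ independent of $Q$.

Thus, up to total mass $Ce^{-cQ^2}+o(1)$, the truncated kernel equals
$$\sum_{u\in S}\frac{\mathbb P_u(E)}{\kappa_n}\cdot\frac1n\sum_{\delta n\le T\le14Rn}\mathbb P_u\big(|\mathrm{LE}(X[0,T])|\le R\ell_n,\ \mathrm{LE}(X[0,T])\in\cdot\ \big|\ E\big).$$

*Step 4: the new branch.* Condition on $X[0,s_n]$ and apply Lemma 2.3(b). That lemma holds along arbitrary sequences, so it is uniform over small initial paths and over $T/n\in[\delta,14R]$. Together with (4.4) and (4.5), it shows that the last kernel converges weakly to the kernel in (4.1) restricted to $\delta\le t\le R$. The convergence is uniform over the retained configurations.

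The same lemma shows that $\xi_{k+1}$ is regular, and that $\mathcal E(A^{Q'},\xi_{k+1})=o(\kappa_n)$ for each fixed $Q'\le Q$. By (2.2), this extends (H2) at radius $Q'$ to $k+1$ branches. Letting $n\to\infty$, then $Q\to\infty$ and then $\delta\to0$ completes the induction. ∎

## 5. From moments to scaling limits

### 5.1. Dividing by the volume

Under $\mathbb N_n$ or $\mathbb N$, let $\mathbf s_k$ now denote the code of $k$ independent points with law $\mu/V$.

**Lemma 5.1.** *For every $a>0$, the distribution of $(V,\mathbf s_k)$ under $\mathbb N_n(\,\cdot\,;V>a)$ converges weakly to its distribution under $\mathbb N(\,\cdot\,;V>a)$.*

*Proof.* Let $T_R$ be the ball of radius $R$ about the root, and let $V_R:=\mu(T_R)$. For a bounded continuous function $F\ge0$ of the code, define a finite measure on $[0,\infty)$ by
$$\pi_n(\cdot):=\mathbb N_n\Big[\int_{T_R^k}F\,\mathrm d\mu^{\otimes k};\ V_R\in\cdot\Big].$$
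Define $\pi$ in the same way from $\mathbb N$.

The $j$-th moment of $\pi_n$ is the $\mathcal M_n^{k+j}$-integral of $F$ over the codes whose $k+j$ points all have height at most $R$. This set has $\mathcal M^{k+j}$-null boundary, so the moments converge by Proposition 4.1. By (4.1), the limiting moments are at most $\|F\|_\infty(k+j)!\,R^{2(k+j)}$. They satisfy Carleman's condition, and hence $\pi_n\to\pi$ weakly.

Integrate $v^{-k}\psi(v)$ against these measures, where $\psi$ is bounded, continuous and zero near $0$. On $\{H\le R\}$ we have $T_R=T$. So by (3.1) and (1.2), letting $R\to\infty$ gives
$$\mathbb N_n[\psi(V)F(\mathbf s_k)]\to\mathbb N[\psi(V)F(\mathbf s_k)].$$
The lemma follows because $\mathbb N(V=a)=0$. ∎

### 5.2. Proofs of Theorems 1.2 and 1.1

*Proof of Theorem 1.2.* First take $\Phi=V$. Let $\mathbf T^k$ be the subtree spanned by the root and the $k$ sampled points, with mass $V/k$ at each sampled point. It is a continuous function of $(V,\mathbf s_k)$, so it converges by Lemma 5.1. Under $\mathbb N$ we have $\mathbf T^k\to\mathbf T$ almost everywhere, because $\mu$ has full support. It remains to show that for every $\delta>0$,
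$$\lim_{k\to\infty}\limsup_{n\to\infty}\mathbb N_n\big(V>a,\ \mathrm d_{\rm GHP}(\mathbf T,\mathbf T^k)>4\delta\big)=0.\tag{5.1}$$
We use the metric $\mathsf d^+(x,y):=\mathsf d(x,y)+|\varphi(x)-\varphi(y)|$ on the rescaled tree.

By (3.1) we may assume $H,V\le R$. Choose $\varepsilon<a$ with $2C_1\varepsilon^{1/8}<\delta$. Discard the exceptional event of Corollary 3.2(b), whose $\mathbb N_n$-measure is at most $CR\varepsilon$.

Call $x\in\mathfrak P$ *heavy* if $|\mathfrak P(x)|>\varepsilon v_n$. Heavy vertices without heavy children have disjoint pasts, so there are at most $R/\varepsilon$ of them. Each of these pasts contains a sampled point, except with conditional probability at most $(R/\varepsilon)(1-\varepsilon/R)^k$. In that case all heavy vertices lie in $\mathbf T^k$. Every vertex outside $\mathbf T^k$ then belongs to the past of a vertex that is adjacent to $\mathbf T^k$ and is not heavy. By Corollary 3.2(b), $\mathbf T^k$ is $\delta$-dense for $\mathsf d^+$ when $n$ is large. As $\varepsilon$ can be arbitrarily small, this controls the Hausdorff distance.

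Next fix a large $k'$ for which this density holds outside a set of small measure. The codes $\mathbf s_{k'}$ are tight. So, outside another set of small measure, $T$ has a partition into at most $N$ sets of $\mathsf d^+$-diameter at most $3\delta$, with $N$ independent of $n$. Choose such a partition as a function of the tree. The masses that $\mathbf T$ and $\mathbf T^k$ give to its cells differ in total by at most $R\sqrt{N/k}$ in conditional expectation. This controls the Prokhorov distance and proves (5.1).

Now let $\Phi$ be $H$ or $W$. Corollary 3.2(b) with $x=0$ gives
$$\mathbb N_n(\Phi>a,\ V\le\varepsilon)\le C\varepsilon\qquad\text{whenever }C_1\varepsilon^{1/8}<a.$$
The function $\Phi$ is continuous, and $\mathbb N(\Phi=a)=0$ by (1.2). Apply the case already proved on $\{V>\varepsilon\}$, and let $\varepsilon\to0$. ∎

*Proof of Theorem 1.1.* By Theorem 1.2 and (1.2),
$$\mathbb P(\mathrm{rad}_{\rm int}\ge\ell_n)\sim2q_n,\qquad\mathbb P(\mathrm{rad}_{\rm ext}\ge\sqrt n)\sim\mathfrak u\,q_n,\qquad q_n=\frac{\beta\lambda_n^{2/3}}{\chi n}.$$
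In the first formula choose $n$ with $\ell_n=m$, so that $n\sim m\lambda_m^{1/3}/\beta$. In the second take $n=r^2$. ∎

### 5.3. Proof of Theorem 1.3

Let $F$ be bounded and $1$-Lipschitz for the local distance. Let $g$ be a continuous probability density supported in $[r,r+1]$, where $r\ge1$. Write $\mathbf T_x$ for $\mathbf T$ rerooted at $x$, with spatial map $\varphi-\varphi(x)$. Set
$$\Psi(\mathbf T):=\int F(\mathbf T_x)\,g(\mathsf d(o,x))\,\mu(\mathrm dx).$$
This function is continuous, vanishes if $H<r$, and is bounded by $CV_{r+1}$. By Proposition 4.1, $\mathbb N_n[V_{r+1}^2]$ is bounded. Theorem 1.2 therefore gives $\mathbb N_n[\Psi]\to\mathbb N[\Psi]$.

Translating $x$ to the origin, we have
$$\mathbb N_n[\Psi]=\ell_n^{-1}\sum_mg(m/\ell_n)\,\mathbb EF\big(\mathfrak P(\gamma_m)\text{ rescaled and rooted at }0\big).$$
The tree $\mathfrak P(\gamma_m)$ agrees with the whole component up to distance $m$ from $0$. Hence $\mathbb N_n[\Psi]=\mathbb EF(\mathbf U_n)+O(e^{-r})+o(1)$.

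Bismut's decomposition of the excursion says that, under $\mathbb N(\mathrm d\mathbf T)\mu(\mathrm dx)$, the height $t$ of $x$ is Lebesgue distributed, and $\mathbf T_x$ is $\mathbf U$ with its half-line cut at $t$. Hence $\mathbb N[\Psi]=\mathbb EF(\mathbf U)+O(e^{-r})$. Letting $r\to\infty$ proves that $\mathbf U_n\Rightarrow\mathbf U$.

For the walk we use Croydon's theorem [8, Theorem 7.2], which for trees reads as follows. Suppose that random rooted trees with compact balls, measures of full support and continuous maps into a Euclidean space converge in law locally. Suppose also that their effective resistances satisfy
$$\lim_{r\to\infty}\liminf_{n\to\infty}\mathbb P\big(R_{\rm eff}(o,\{x:\mathsf d(o,x)\geq r\})\ge y\big)=1\quad\text{for all }y.\tag{5.2}$$
Then the annealed laws of the images of the associated Markov processes converge in the Skorokhod topology.

We apply this to the vertex set of $\mathbf U_n$, with the map $x\mapsto(\mathsf d(o,x),\varphi(x))$ and the measure $\deg(x)/(2v_n)$. This measure is obtained by moving half the mass of each vertex to its parent, so the limit is still $\mathbf U$. The associated process is simple random walk jumping at rate $2\ell_nv_n$.

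To check (5.2), return to the unscaled tree. Let $\mathcal N_m$ be the number of vertices at distance $m$ from $0$ that lie on a geodesic from $0$ to distance $2m$. They give $\mathcal N_m$ points in the ball of radius $2m$ at mutual distances at least $2m$. The convergence of $\mathbf U_n$ therefore shows that $(\mathcal N_m)$ is tight.

At each of the first $m$ levels, at most $\mathcal N_m$ edges lead to distance $2m$. By the Nash-Williams inequality, the resistance to distance $2m$ is at least $m/\mathcal N_m$. Taking $m=r\ell_n/2$ gives (5.2).

The limit process is continuous, so the convergence is locally uniform. The law of large numbers for the jump times transfers it to the discrete-time walk. ∎

## Appendix A. Standard estimates for random walks

*Proof of Lemma 2.1.* By reversal,
$$\sum_{T\le N}\mathrm{Cap}_T(A)=\sum_x\mathbb P_x(X[0,N]\text{ hits }A).$$
Let $s:=n(\log n)^{-1/2}=o(s_n)$. By (2.1), a walk that hits $A$ by time $N$ makes its last visit by time $N+s$ with conditional probability $1-o(1)$. The sum over $x$ of the probability of a last visit by time $N+s$ is $(N+s+1)\mathrm{Cap}(A)$. This proves the first claim. The second follows because $\mathrm{Cap}_T(A)$ decreases to $\mathrm{Cap}(A)$. ∎

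*The constant in (F3) for $d=4$.* Let $a_n$ be the probability that $X(n,\infty)$ avoids $\mathrm{LE}(X[0,n])$. Then $\mathbb E\rho_n=\sum_{t\le n}a_t$, and $\rho_n/(na_n)\to1$ in probability [15, Theorem 7.7.5].

Let $X'$ be an independent walk from $0$. By reversibility of loop-erasure, $a_n$ is the probability that $X'[1,\infty)$ avoids $\mathrm{LE}(X[0,n])$. By [17], the probability that $X'[1,n]$ avoids $\gamma$ is asymptotic to $\beta(\log n)^{-1/3}$ for some $\beta>0$.

These two events differ only if $X$ has no cut time in $[n/2,n]$, or $X[n/2,\infty)$ hits $X'[0,n]$, or $X'[n,\infty)$ hits $X[0,n]$. By (F1), (F2) and (2.1), this has probability $O(\log\log n/\log n)$. ∎

*Proof of Lemma 2.2.* We first show that $\mathbb E\Lambda(X[0,L])\le C\ell_L$. This is trivial for $d\ge5$.

For $d=4$, split $[0,L]$ into $\lceil(\log L)^{1/3}\rceil$ equal intervals. By (F1), each contains a cut time, except with probability $O((\log L)^{-1/3})$. When each does, splitting any subpath at its first and last cut times gives $\Lambda\le\rho_L+C\ell_L$. Since always $\Lambda\le L+1$, the claim follows from (F3).

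If a path is cut into pieces $\omega^i$, then (2.3) gives
$$\Lambda(\omega)\le\sum_i(\Lambda(\omega^i)+1).\tag{A.1}$$
Capacity is also subadditive. Cut $X[0,n]$ into about $\sqrt n$ pieces of length about $\sqrt n$. Both quantities are then bounded by sums of independent variables of size $O(\sqrt n)$, with total means $O(\ell_n)$ and $O(\kappa_n)$. Hoeffding's inequality bounds the two probabilities by $\exp(-c\sqrt n/(\log n)^2)$. ∎

*Proof of Lemma 2.3.* (a) By (F3) and monotonicity, $\sigma_{s\ell_n}/n\to s$ locally uniformly in probability. Donsker's theorem gives the convergence of the rescaling.

For regularity it suffices, by monotonicity, to treat $\gamma[a\ell_n,b\ell_n]$ for fixed $a<b$. The lower bound on its capacity follows from (F4) and subadditivity. For $a=0$ the upper bound is (F4).

For $a>0$ and small $\delta$, with probability tending to one $X$ has a cut time in $[(a-2\delta)n,(a-\delta)n]$. After this time, the loop-erasures of $X$ and of $X[(a-2\delta)n,\infty)$ agree. By (F3), our segment lies within the first $(b-a+4\delta)\ell_n$ steps of the second loop-erasure. Now apply (F4) and let $\delta\to0$.

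(b) Let $X'$ be the walk after time $s_n$, and fix a small $\delta>0$. By (2.1) and (F1), the following hold with probability tending to one: $X'[\delta n,\infty)$ avoids the initial path, and $X'$ has cut times in $[\delta n,2\delta n]$ and in $[(t-2\delta)n,(t-\delta)n]$.

These are then also cut times of $X$, after the shift by $s_n$. So $\xi$ consists of a segment of $\mathrm{LE}(X')$ and two end pieces. By Lemma 2.2 and (A.1), the end pieces have length at most $C\delta\ell_n$ and capacity at most $C\delta\kappa_n$, with probability tending to one. Their diameters divided by $\sqrt n$ tend to zero in probability as $n\to\infty$ and then $\delta\to0$. The first claim therefore follows from (a).

Finally,
$$\mathcal E(A_n,\xi)\le\mathrm{Cap}(X[0,2s_n])+\mathcal E(A_n,X[2s_n,T]).$$
The first term is $o(\kappa_n)$ in probability. For the second, condition on the increments after time $2s_n$, and use $\sup_{u,y}\mathbb E\,G(u,X_{2s_n}+y)\le Cs_n^{1-d/2}$. By (F2), its expectation is at most $C\,\mathrm{Cap}(A_n)\,s_n^{1-d/2}\kappa_n=o(\kappa_n)$. ∎
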